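# The Coase Conjecture with Mechanisms and Thin Tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers a durable good to a buyer whose private value is continuously distributed and bounded away from her cost. In each period of an infinite horizon she offers an arbitrary menu of lotteries and sees the buyer's choice, but cannot commit to later menus. Under an integral condition on the lower tail of the distribution, her revenue in every perfect Bayesian equilibrium converges to the lowest value as discounting vanishes. In a family of smooth distributions, the Coase conjecture fails as soon as this condition does, despite the gap and even with posted prices.

## 1 Introduction

Coase (1972) conjectured that a durable-good monopolist who can revise her offers quickly loses her market power. Consider a seller (she) with zero cost and a buyer (he) whose private value is at least $\underline v>0$. This is the *gap case*, in which the conjecture is usually regarded as settled. The classical proofs, however, confine the seller to posted prices and require enough probability near $\underline v$. Can she escape the conjecture by offering richer mechanisms? And is the gap alone enough?

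This paper answers both questions for a continuum of values. In each period the seller may offer any menu of lotteries over trade and payments, and she observes what the buyer picks. Theorem 1 shows that, under a tail condition on the value distribution $F$, all equilibria become efficient and revenue converges to $\underline v$ as the discount factor $\delta$ tends to one. If $\int\log(1/F(v))\,dv<\infty$, the error is of order $1-\delta$.

The gap alone is not enough. For $F(v)\propto e^{-\lambda/(v-\underline v)}$, the tail condition holds exactly when $\lambda\le\underline v$. Theorem 2 shows that for every $\lambda>\underline v$ there are posted-price equilibria whose revenue stays bounded away from $\underline v$. To my knowledge, this is the first failure of the conjecture in the standard gap-case model.

Why does the tail matter? To charge high types more than $\underline v$, the seller must delay lower types. Once the high types have left, she is tempted to sell to everyone at $\underline v$. She resists only if she can discriminate profitably among the remaining types, which requires delaying still lower ones. This regress can be sustained only when probability vanishes very fast near $\underline v$.

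Mechanisms make this logic hard to formalize. With prices, every posterior is a truncation of the prior. With menus, the buyer can randomize over messages, and the posteriors can have holes or very thin tails even when the prior is uniform. The usual backward induction then has nowhere to start.

I use the method of Banchio and Yang (2021). They bound revenue in a two-period model of repeated sales by replacing sequential rationality with necessary conditions on the allocation rule. Those conditions oppose the direction in which the seller wants to discriminate, so their constrained design problem is solved by static prices. Here the necessary condition is that, for every $w$, the types below $w$ pay on average nearly $\underline v$ times the discounted probability that type $w$ trades. It involves neither time nor beliefs, and as $\delta\to1$ it leaves the seller only the single price $\underline v$.

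The results extend those of Fudenberg, Levine and Tirole (1985) and Gul, Sonnenschein and Wilson (1986), who treat posted prices. The latter assume a Lipschitz condition that amounts to $F(v)\ge c(v-\underline v)$. Theorem 1 weakens this condition even for posted prices. Ausubel and Deneckere (1989) construct non-Coasian equilibria when there is no gap. Theorem 2 combines their slowly falling prices with stick-and-carrot punishments in the style of Abreu (1986).

The mechanisms are those of Bester and Strausz (2001) and Skreta (2006). Skreta shows that prices are optimal over a finite horizon. As Doval and Skreta (2024) explain, these methods do not readily extend to an infinite horizon. Doval and Skreta solve the infinite-horizon game for two values, also allowing the buyer's message to be hidden from the seller. Whitmeyer (2026) obtains a Coasian limit for menus of bundles of goods with binary values, with a bound that relies on an atom at the lowest type. The conjecture is known to fail when contracts can store information across periods (Brzustowski, Georgiadis-Harris and Szentes, 2023).

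The closest work in technique is Liu, Mierendorff, Shi and Zhong (2019). They relax sequential rationality to a floor on the seller's continuation payoff, and their answer also depends on the lower tail. I borrow this floor. Their seller chooses reserve prices, so play is described by a path of cutoffs. The new step here, Lemma 2, converts the floor into a constraint on the allocation when no such path exists.

Section 2 sets up the game, Section 3 proves the Coasian bound, Section 4 treats thin tails, and Section 5 concludes.

## 2 Model

The seller owns one unit of a durable good, worth $0$ to her. The buyer privately knows his value $v\in V=[\underline v,\overline v]$, where $0<\underline v<\overline v$. Its distribution function $F$ is continuous, and $F(v)>0$ for $v>\underline v$. Periods are $t=0,1,\dots$, and the common discount factor is $\delta\in(0,1)$. Write $\varepsilon=1-\delta$.

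An *outcome* is a pair $(q,p)\in\{0,1\}\times[-B,B]$, consisting of a trade decision and a payment. The bound $B\ge\overline v$ only keeps payoffs finite. In period $t$ the outcome gives the buyer $\delta^t(qv-p)$ and the seller $\delta^tp$. The game ends in the first period $T$ with $q=1$. Set $T=\infty$ if there is none, and $\delta^\infty=0$.

A *mechanism* consists of a set of messages and a lottery over outcomes for each message. It includes a null message that yields $(0,0)$. It is a *posted price* $p$ if every message yields $(1,p)$ or $(0,0)$ for sure, and some message yields $(1,p)$. The seller chooses from a family $\mathcal M$ that contains every posted price in $[0,\overline v]$ and is otherwise arbitrary.

Each period begins with a public signal, uniform on $[0,1]$. The seller then offers a mechanism, the buyer sends a message, and the outcome is drawn. All of these are publicly observed.

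#### Strategies and Beliefs

The seller's strategy maps public histories to distributions over $\mathcal M$. The buyer's maps his type and the public history to distributions over messages. All spaces are standard Borel, and lotteries, strategies and beliefs are jointly Borel in their arguments.

For a history $h$ at the start of a period, let $\mu_h$ be the seller's belief, $R_h$ her continuation revenue, and $U_h(v)$ the continuation payoff of type $v$. At the initial history, write $R$ and $U$.

#### Equilibrium

A perfect Bayesian equilibrium (PBE) satisfies three conditions.

- The seller's strategy is optimal at every public history, given her belief.
- The buyer's strategy is optimal at every public history, for every type in $V$.
- The initial belief is $F$, and only messages change beliefs. After any offer, on or off path, the new belief is a version of the conditional distribution of $v$ given the message.

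No refinement or stationarity is imposed.

#### Distributional Assumption

For $w>\underline v$, define
$$A(w)=\exp\Big(\frac1{\underline v}\int_w^{\overline v}(s-\underline v)\,d\log F(s)\Big).$$

**Assumption 1 (Tail).** $\displaystyle\int_{\underline v}^{\overline v}\frac{dw}{(w-\underline v)^2A(w)}=\infty$.

By Tonelli's theorem, as $w\downarrow\underline v$ the function $A$ increases to
$$A_0=\exp\Big(\frac1{\underline v}\int_{\underline v}^{\overline v}\log\frac1{F(s)}\,ds\Big).$$
Assumption 1 therefore holds whenever $A_0<\infty$. This covers every density bounded away from zero, and more generally every $F$ with $F(v)\ge c(v-\underline v)^m$ for some $c,m>0$.

## 3 Main Result

Call $\mathcal M$ a *compact family of finite menus* if, for some $K$, its mechanisms have $K$ non-null messages and form a closed subset of $\Delta(\{0,1\}\times[-B,B])^K$. Examples are the posted prices in $[0,\overline v]$ and the family of all menus of $K$ lotteries.

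**Theorem 1.**

*(i) If $\mathcal M$ is a compact family of finite menus, a PBE exists.*

*(ii) Under Assumption 1, there is a function $b$, depending only on $F$, such that $b(\delta)\to0$ as $\delta\to1$ and, for every $\mathcal M$ and every PBE,*
$$\underline v\le R\le\underline v+b(\delta),\qquad \mathbb E[1-\delta^T]\le b(\delta)/\underline v .$$
*If $A_0<\infty$, one can take $b(\delta)=\overline vA_0(1-\delta)$.*

Part (i) is a fixed-point argument, given in Appendix A.5. Part (ii) is proved in Section 3.1. An example shows the conflict behind it.

**Example 1.** Let $v$ be uniform on $[1,3]$. With commitment, the seller charges $3/2$ and earns $9/8$.

Take $w$ just above $3/2$. Type $w$ trades immediately, while the types below $w$ pay almost nothing on average. This cannot happen in equilibrium. If type $w$ trades immediately, a seller who has not traded learns that $v\le w$, and she can then collect $1$ from everyone who remains. The same objection applies to any substantial jump in the allocation. The proof shows that gradual increases are ruled out too, so that revenue is at most $1+3e^2(1-\delta)$.

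### 3.1 Proof of the Main Result

Step 1 derives a condition that every equilibrium allocation satisfies. Step 2 imposes it on a static design problem. Step 3 bounds the value of that problem.

**Step 1.** Fix a PBE. Each $U_h$ is a supremum, over the buyer's strategies, of affine functions with slopes in $[0,1]$. It is therefore convex, with slopes in $[0,1]$. The null message ensures $U_h\ge0$.

Let $Q(v)=U'(v-)$ for $v>\underline v$, and let $Q(\underline v)=Q(\underline v+)$. Let $P(v)$ be the expected discounted payment of type $v$. Since other types can copy type $v$, the number $\mathbb E[\delta^T\mid v]$ is a subgradient of $U$ at $v$. As $F$ has no atoms, for almost every $v$,
$$\mathbb E[\delta^T\mid v]=Q(v),\qquad P(v)=vQ(v)-U(v).$$

**Proposition 1.** *In every PBE, for every $w\in(\underline v,\overline v]$,*
$$\mathbb E\big[P(v)+U(\underline v)\;\big|\;v\le w\big]\ \ge\ \delta\,\underline v\,Q(w).\tag{1}$$

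The proposition rests on two lemmas.

**Lemma 1.** *$R_h\ge\underline v$ at every history $h$.*

*Proof.* See Appendix A.1. ∎

This floor goes back to the classical papers. The averaging proof given here also appears in Whitmeyer (2026).

Let $h_t$ be the equilibrium history at the start of period $t$, and let $\mu_t=\mu_{h_t}$. Fix $w\in(\underline v,\overline v]$. Let $\tau$ be the first period $t\le T$ with $\mu_t((w,\overline v])=0$, and let $\tau=\infty$ if there is none.

**Lemma 2.** *For almost every $v$, $\ \mathbb E[\delta^{\min(T,\tau)}\mid v]\ge\delta\,Q(w)$.*

*Proof.* See Appendix A.2. ∎

In words, whatever the buyer's type, the seller does not wait much longer to trade or to rule out values above $w$ than type $w$ waits for the good.

*Proof of Proposition 1.* The lowest type can copy type $v$ before period $\tau$ and send the null message afterwards. Hence
$$U(\underline v)+\mathbb E\Big[\sum_{t<\tau}\delta^tp_t\,\Big|\,v\Big]\ge\underline v\,\mathbb E\big[\delta^T\mathbf 1_{T<\tau}\mid v\big].$$
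On the event $\tau<\infty$ we have $v\le w$ almost surely. Lemma 1 therefore gives
$$\mathbb E\Big[\mathbf 1_{v\le w}\sum_{t\ge\tau}\delta^tp_t\Big]=\mathbb E[\delta^\tau R_{h_\tau}]\ge\underline v\,\mathbb E[\mathbf 1_{v\le w}\delta^\tau].$$
Integrate the first inequality over $v\le w$ and add the second. Since $\delta^T\mathbf 1_{T<\tau}+\delta^\tau=\delta^{\min(T,\tau)}$, Lemma 2 yields (1). ∎

**Step 2.** Now discard the game and keep only (1).

| Original problem | Relaxed problem |
|---|---|
| Choose a PBE | Choose a static mechanism $(Q,P)$ |
| Buyer's optimality at all histories | Incentive compatibility and participation |
| Seller's optimality and Bayes' rule | Constraint (1) for every $w$ |

Let $\eta$ be the measure on $(\underline v,\overline v)$ defined by $Q(v)=Q(\underline v)+\eta((\underline v,v))$. Its total mass is at most $1$. Because $U(v)=U(\underline v)+\int_{\underline v}^vQ$, for almost every $v$,
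$$P(v)+U(\underline v)=\underline vQ(\underline v)+\int_{(\underline v,v)}s\,\eta(ds).$$
Up to a rebate, the mechanism is thus a random price, and $\eta$ is the weight on prices above $\underline v$. Define
$$S(w)=\int_{(\underline v,w)}(s-\underline v)\,\eta(ds),\qquad Y(w)=\int_{(\underline v,w)}sF(s)\,\eta(ds),\qquad Z(w)=S(w)+\varepsilon\underline v .$$
Here $S$ measures the markups, and $Y$ measures the sales they forgo. By Fubini's theorem,
$$\mathbb E\big[\mathbf 1_{v\le w}(P(v)+U(\underline v))\big]=F(w)\big(\underline vQ(w)+S(w)\big)-Y(w).\tag{2}$$
Since $Q\le1$, constraint (1) implies
$$Y(w)\le F(w)Z(w)\qquad\text{for all }w\in(\underline v,\overline v].\tag{3}$$

For the objective, take $w=\overline v$ in (2). Use $U(\underline v)\ge0$, $Y(\overline v)\ge\underline v\int F\,d\eta$, and $\mathbb E[Q(v)]=Q(\overline v)-\int F\,d\eta$. The result is
$$(R-\underline v)+\underline v\,\mathbb E[1-\delta^T]\le S(\overline v).\tag{4}$$
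Both terms on the left are nonnegative. It remains to bound $S(\overline v)$ subject to (3).

**Step 3.** Constraint (3) limits how fast markups can accumulate.

**Claim 1.** *For every $w_0\in(\underline v,\overline v]$, $\ Z(\overline v)\le(\overline v/\underline v)\,A(w_0)\,Z(w_0)$.*

*Proof.* Let $\kappa(s)=1-\underline v/s$, which is increasing. For $w\ge w_0$,
$$Z(w)-Z(w_0)=\int_{[w_0,w)}\frac{\kappa(s)}{F(s)}\,dY(s).$$
Substitute $1/F(s)=1/F(w)+\int_s^wF^{-2}\,dF$ and exchange the order of integration. Monotonicity of $\kappa$ and then (3) give
$$Z(w)-Z(w_0)\le\frac{\kappa(w)Y(w)}{F(w)}+\int_{w_0}^w\frac{\kappa Y}{F^2}\,dF\le\kappa(w)Z(w)+\int_{w_0}^w\kappa Z\,d\log F .$$
Put $\tilde Z(w)=\underline vZ(w)/w$. The inequality becomes
$$\tilde Z(w)\le Z(w_0)+\int_{w_0}^w\frac{s-\underline v}{\underline v}\,\tilde Z(s)\,d\log F(s).$$
The integrating measure is finite and atomless on $[w_0,\overline v]$. Gronwall's inequality gives $\tilde Z(\overline v)\le A(w_0)Z(w_0)$. ∎

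If $A_0<\infty$, let $w_0\downarrow\underline v$. Then $Z(w_0)\to\varepsilon\underline v$, so $S(\overline v)\le\overline vA_0\varepsilon$.

In general, suppose $(1+\varepsilon)\underline v<\overline v$ and define
$$I(\delta)=\int_{(1+\varepsilon)\underline v}^{\overline v}\frac{dw}{(w-\underline v)^2A(w)}.$$
Divide the inequality of Claim 1 by $(w_0-\underline v)^2A(w_0)$ and integrate over the same range:
$$\frac{\underline v}{\overline v}\,Z(\overline v)\,I(\delta)\le\int_{\underline v}^{\overline v}\frac{S(w)\,dw}{(w-\underline v)^2}+\int_{(1+\varepsilon)\underline v}^{\overline v}\frac{\varepsilon\underline v\,dw}{(w-\underline v)^2}\le2 .$$
The first integral is at most the mass of $\eta$, by Tonelli's theorem, and the second is at most $1$. Take $b(\delta)=2\overline v/(\underline vI(\delta))$, and $b(\delta)=\overline v$ for smaller $\delta$. Assumption 1 says that $I(\delta)\to\infty$. Together with (4) and Lemma 1, this proves part (ii). ∎

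**Remark 1.** At $\varepsilon=0$, Assumption 1 and (3) force $\eta=0$. The relaxed problem is then solved by posting $\underline v$.

**Remark 2.** The tail condition is imposed only on the prior. Posteriors may violate it, and the proof never examines their shape.

## 4 Extension: Thin Tails

Is Assumption 1 an artifact of the relaxation? For $\lambda>0$, consider
$$F_\lambda(v)=\exp\Big(\frac\lambda{\overline v-\underline v}-\frac\lambda{v-\underline v}\Big).$$
Its density is smooth, bounded, and positive on $(\underline v,\overline v]$. Here $A(w)=\big((\overline v-\underline v)/(w-\underline v)\big)^{\lambda/\underline v}$, so Assumption 1 holds if and only if $\lambda\le\underline v$.

**Theorem 2.** *Let $F=F_\lambda$ with $\lambda>\underline v$, and let $\mathcal M$ consist of the posted prices in $[0,\overline v]$. There is $c>0$ such that, for every $\delta$ close enough to $1$, some PBE has $R\ge\underline v+c$.*

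In the posted-price game with prior $F_\lambda$, all equilibria are therefore Coasian in the limit if and only if $\lambda\le\underline v$.

The equilibrium price falls slowly. Nearly all remaining probability lies close to the highest remaining value, so delaying the others costs little. A deviation triggers one deep price cut, after which the slow decline resumes.

*Proof.* Rescale so that $\underline v=1$ and $\lambda>1$. Index types by $v(z)=1+\lambda/z$, so that $F(v(z))$ is proportional to $e^{-z}$. *State $z$* means that the belief is $F$ conditioned on $v\le v(z)$. The initial state is $z_{\rm in}=\lambda/(\overline v-1)$.

*Constants.* Fix $\hat v\in(1,\lambda)$. Choose $k\ge2$ with $\lambda k^3\ge\hat v(1+k)(1+k+k^2)$, and let $C=1+2k+2k^2$. Choose $z_0\ge z_{\rm in}$ so large that
$$v(z_0)\le\hat v,\qquad z_0\ge\lambda C(1+C),\qquad 2(1+C)^2ne^{-n}\le1\ \text{ for all }n\ge z_0/2 .$$
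These constants do not depend on $\delta$. Assume $\varepsilon\le1/z_0$, and define
$$\alpha(\zeta)=\log(1+k\zeta+k\zeta^2),\qquad\beta(\zeta)=\frac{k^2\zeta}{1+\zeta}.$$
Both functions are increasing and concave on $[0,\infty)$, the first because $k\ge2$. Both vanish at $0$, so $\alpha(\zeta)\le k\zeta$ and $\beta(\zeta)\le k^2\zeta$.

*Price paths.* For $z\ge z_0$, let $\phi(z)=z+\alpha(\varepsilon z)$ and $z_j=\phi^j(z)$. Define
$$p(z)=\varepsilon\sum_{j\ge1}\delta^{j-1}v(z_j),\qquad L(z)=\varepsilon\sum_{j\ge1}\delta^{j-1}e^{z-z_j}v(z_j).$$
Both are continuous, and $p$ decreases to $1$. Moreover,
$$p(z)=\varepsilon v(\phi(z))+\delta p(\phi(z)).\tag{5}$$
So type $v(\phi(z))$ is indifferent between paying $p(z)$ now and $p(\phi(z))$ next period.

For $y\ge\max(z,z_0)$, the *plan* $(z,y)$ starts in state $z$ and posts $p(y),p(\phi(y)),\dots$. The successive cutoffs are $v(\phi(y)),v(\phi^2(y)),\dots$. By (5) and summation by parts, its revenue is
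$$\Pi(z,y)=p(y)-e^{z-y}L(y)\ \ge\ \Pi(y,y).$$

**Lemma 3.** *For $z\ge z_0$ and $\zeta=\varepsilon z$,*
$$L(z)\le\frac{\hat v}{kz(1+\zeta)},\qquad\Pi(z,z)-1\ge g(z):=\frac{\lambda\varepsilon}{\zeta+\alpha(\zeta)+\beta(\zeta)}\ge\frac\lambda{(1+k+k^2)z}.$$

*Proof.* See Appendix A.3. ∎

*Punishments.* Let $n(z)=z/(1+\varepsilon z)$ and $\pi(z)=g(z+n(z))$. Then $\pi(z)\le g(z)$. Call a plan $(z,y)$ a *punishment* if $z\ge z_0$, $y\ge z+n(z)$, and $\Pi(z,y)=1+\pi(z)$.

**Lemma 4.** *The following holds for all sufficiently small $\varepsilon$. For every $z\ge z_0$ and every price $r>1$, there is a punishment $(z',y)$ with $z'\ge z$, chosen measurably, such that:*

*(a) either $r=\varepsilon v(z')+\delta p(y)$, or $z'=z$ and $r>\varepsilon v(z)+\delta p(y)$;*

*(b) $(1-e^{z-z'})\,r+\delta e^{z-z'}(1+\pi(z'))\le1+\pi(z)$.*

*Proof.* See Appendix A.4. ∎

*Strategies.* Play is governed by a current plan $(z,y)$ with $z\ge z_0$, which is either a punishment or has $y=z$. In both cases $\Pi(z,y)\ge1+\pi(z)$. The seller is to post $p(y)$. If the buyer refuses her actual price $r$, the next plan $(z',y')$ is:

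- $(\phi(y),\phi(y))$, if $r=p(y)$;
- the punishment of Lemma 4, if $r>1$ and $r\ne p(y)$;
- the current plan, with unchanged belief, if $r\le1$.

The buyer accepts every $r\le1$. He accepts $r>1$ if and only if $r\le\varepsilon v+\delta p(y')$. By (5) and Lemma 4(a), beliefs follow Bayes' rule whenever refusal has positive probability.

*Buyer's incentives.* A price $r\le1$ is below all future prices, so accepting is optimal. If $r>1$, buying $j$ periods from now rather than $j+1$ gains $\delta^j\varepsilon(v-c_j)$, where
$$c_0=\frac{r-\delta p(y')}\varepsilon\ge v(z'),\qquad c_j=v(\phi^j(y'))\quad(j\ge1).$$
The $c_j$ decrease, so every type does best by buying at the first $j$ with $v\ge c_j$.

*Seller's incentives.* A one-shot deviation to $r\le1$ earns at most $1$. One to $r>1$ earns at most $1+\pi(z)$, by Lemma 4(b). Neither is profitable. Payoffs are bounded and discounted, so no deviation is.

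*The first period.* Take any PBE $\sigma$ of the whole game, which exists by Theorem 1(i). For each realization of the first public signal, keep $\sigma$ if it earns at least $\Pi(z_{\rm in},z_0)$. Otherwise, let the seller post $p(z_0)$. Types $v\ge v(\phi(z_0))$ accept, and a refusal leads to the plan $(\phi(z_0),\phi(z_0))$. Any other first price is followed by play according to $\sigma$, and so earns less than $\Pi(z_{\rm in},z_0)$.

This is a PBE. By Lemma 3, its revenue is at least $1+\lambda/((1+k+k^2)z_0)$. ∎

## 5 Conclusion

With a continuum of values and a gap, arbitrary menus of lotteries do not protect the seller from the Coase conjecture, provided the lower tail is not too thin. When it is too thin, posted prices can already protect her. In the family $F_\lambda$, the threshold delivered by the relaxed problem is the true one.

Two questions are not settled here. Theorem 2 covers one family of distributions and posted prices, so I do not claim that Assumption 1 is necessary in general. Also, Lemma 2 uses the seller's observation of messages. It does not cover the hidden messages of Doval and Skreta (2022).

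## Appendix A: Omitted Proofs

### A.1 Proof of Lemma 1

The players' payoffs sum to the discounted surplus, so
$$R_h+\int U_h\,d\mu_h\le\int v\,d\mu_h.$$
The seller can post $\overline v$ forever, and $U_h\ge0$. Hence $R_*:=\inf_hR_h$ lies in $[0,\overline v]$.

Take $0\le p<\varepsilon\underline v+\delta R_*$. Let the seller post $p$ at $h$ and then return to her strategy. Suppose the buyer refuses with positive probability. Then there is a history $h'$ following a refusal at which $v-p\le\delta U_{h'}(v)$ for $\mu_{h'}$-almost every $v$. Integrating gives
$$p\ge\varepsilon\int v\,d\mu_{h'}+\delta R_{h'}\ge\varepsilon\underline v+\delta R_*,$$
a contradiction. So the price is accepted, and $R_h\ge p$. It follows that $R_*\ge\varepsilon\underline v+\delta R_*$, that is, $R_*\ge\underline v$. ∎

### A.2 Proof of Lemma 2

The claim is trivial if $F(w)=1$, so assume otherwise. Let $\mu_{t+1}$ denote the belief after the period-$t$ message, even if trade follows. Whenever $\mu_t((w,\overline v])>0$, define
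$$w_t=\inf\{s>w:\mu_t((w,s])>0\}.$$
Then $w_t\ge w$, and $w_t$ lies in the support of $\mu_t$. Beliefs are a martingale, so $\mu_{t+1}((w,w_t))=0$ almost surely. Hence $w_{t+1}\ge w_t$ when both are defined. Set
$$X_t=\begin{cases}\delta^t\,U'_{h_t}(w_t-)&\text{if }t<\tau\text{ and }t\le T,\\ \delta^T&\text{if }T<t<\tau,\\ \delta^{\tau-1}&\text{if }\tau\le t.\end{cases}$$
I show that $\mathbb E[X_{t+1}\mid v,h_t]\ge X_t$. In the last two cases $X_{t+1}=X_t$, so consider the first.

Let $U^M$ be the buyer's value function after the period-$t$ signal and offer. Let $U^m$ be his value function after the message. Both are convex with slopes in $[0,1]$, and
$$U^m(s)=\mathbb E\big[qs-p+\delta(1-q)U_{h_{t+1}}(s)\big]\le U^M(s)\qquad\text{for all }s\in V.$$
The expectation is over the lottery attached to the message, which is independent of the true type.

The buyer's message is optimal, so $\int(U^M-U^m)\,d\mu_{t+1}=0$ almost surely. By continuity, $U^m=U^M$ on the support of $\mu_{t+1}$.

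Suppose $\mu_{t+1}((w,\overline v])>0$. Then $U^m$ touches $U^M$ from below at $w_{t+1}$, so
$$(U^m)'(w_{t+1}-)\ge(U^M)'(w_{t+1}-)\ge(U^M)'(w_t-).$$
Differentiating the formula for $U^m$ shows that the expectation of $X_{t+1}$ over the lottery is $\delta^t(U^m)'(w_{t+1}-)$.

Suppose instead $\mu_{t+1}((w,\overline v])=0$. Then $X_{t+1}=\delta^t$ whether or not trade occurs.

In both cases, the expectation of $X_{t+1}$ given the type and the message is at least $\delta^t(U^M)'(w_t-)$. Given $h_t$, the signal and the offer are independent of $v$, and $U^M$ averages to $U_{h_t}$. This proves the submartingale inequality. Derivatives pass through the expectations because slopes are bounded.

Finally, $X_t\in[0,1]$, $X_0\ge Q(w)$, and $\lim_tX_t\le\delta^{\min(T,\tau)-1}$. Bounded convergence completes the proof. ∎

### A.3 Proof of Lemma 3

Write $\alpha,\beta$ for $\alpha(\zeta),\beta(\zeta)$. Since $z_j\ge z+j\alpha$ and $v(z_j)\le\hat v$,
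$$L(z)\le\frac{\varepsilon\hat v}{e^\alpha-1}=\frac{\varepsilon\hat v}{k\zeta(1+\zeta)}.$$
This is the first bound.

By concavity, $\phi(z)/z$ is nonincreasing, so $z_j\le z(1+\alpha/z)^j$. Summing a geometric series gives $p(z)-1\ge\lambda\varepsilon/(\zeta+\alpha)$. By the choice of $k$,
$$\frac{\lambda\varepsilon}{\zeta+\alpha}-g(z)=\frac{\lambda\varepsilon\beta}{(\zeta+\alpha)(\zeta+\alpha+\beta)}\ge\frac{\lambda\varepsilon k^2}{(1+k)(1+k+k^2)\,\zeta(1+\zeta)}\ge L(z).$$
Thus $\Pi(z,z)-1\ge g(z)$. The last inequality of the lemma follows from $\alpha+\beta\le(k+k^2)\zeta$. ∎

### A.4 Proof of Lemma 4

Write $\pi(z)=\lambda/\chi(z)$. Then $\chi(z)=z+\gamma(\varepsilon z)/\varepsilon$, where
$$\gamma(\zeta)=\frac\zeta{1+\zeta}+(\alpha+\beta)\Big(\zeta+\frac\zeta{1+\zeta}\Big)$$
and the last term is the function $\alpha+\beta$ evaluated at the bracket. The function $\gamma$ is increasing and concave, with $\gamma(0)=0$ and
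$$\gamma(\zeta)\le\min\{C\zeta,\ C+2\log(1+\zeta)\}.\tag{6}$$
For the second bound, use $\beta\le k^2$ and $\alpha(1+\zeta)\le\log(3k)+2\log(1+\zeta)$. In particular, $d\chi/dz\ge1$ and $z\le\chi(z)\le(1+C)z$.

For $z\ge z_0$ we have $n:=n(z)\ge z_0/2$. If $y\ge z+n$, Lemma 3 and the choice of $z_0$ give
$$e^{z-y}L(y)\le\frac{\hat v\,ne^{-n}}{kz^2}\le\frac\lambda{2\chi(z)^2}.\tag{7}$$

*Part (a).* On the region $z\ge z_0$, $y\ge z+n(z)$, define the continuous function
$$H(z,y)=\Pi(z,y)-1-\pi(z).$$
Its zeros are the punishments. It has three properties.

- $H(z,z+n(z))\ge0$, by Lemma 3.
- $H(z,y)\to-\pi(z)<0$ as $y\to\infty$.
- $\partial H/\partial z\ge\lambda/\chi(z)^2-e^{z-y}L(y)>0$, by (7).

Fix $z$, and let $y^*$ be the largest zero of $H(z,\cdot)$. For each $y\ge y^*$ we have $H(z,y)\le0$. So $H(\cdot,y)$ has exactly one zero $z'(y)$ in the interval $\{z'\ge z:z'+n(z')\le y\}$. By uniqueness, $z'(y)$ is continuous and $z'(y^*)=z$. Also $z'(y)\to\infty$, because $\pi(z'(y))\le p(y)-1\to0$.

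Hence $\varepsilon v(z'(y))+\delta p(y)$ is continuous in $y$ and tends to $1$. If $r$ exceeds its value at $y^*$, take the punishment $(z,y^*)$. Otherwise, take $(z'(y),y)$ for the smallest $y\ge y^*$ at which it equals $r$. These choices are Borel.

*Part (b).* Put $s=z'-z$, $\rho=e^{-s}$, and $\ell=e^{z'-y}L(y)$, so that $p(y)=1+\pi(z')+\ell$. By (a), the left side of (b) equals
$$\delta(1+\pi(z'))+(1-\rho)(\varepsilon v(z')+\delta\ell).$$
It therefore suffices to prove
$$\pi(z)-\pi(z')+\varepsilon\rho\ \ge\ \varepsilon\big(\lambda/z'-\pi(z')\big)+(1-\rho)\ell.\tag{8}$$

Let $\zeta=\varepsilon z$, $\chi_1=\chi(z)$, and $\chi_2=\chi(z')$. The bound $d\chi/dz\ge1$, concavity of $\gamma$, and (7) give, respectively,
$$\pi(z)-\pi(z')\ge\frac{\lambda s}{\chi_1\chi_2},\qquad\frac\lambda{z'}-\pi(z')\le\frac\lambda{\chi_2}\cdot\frac{\gamma(\zeta)}\zeta,\qquad\ell\le\frac\lambda{2\chi_1\chi_2}.$$
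Multiply (8) by $\chi_1\chi_2/\lambda$, and use $\chi_1\chi_2\ge z^2$ and $\varepsilon\chi_1=\zeta+\gamma(\zeta)$. Then (8) follows from
$$s-\tfrac12(1-e^{-s})+Ne^{-s}\ \ge\ \Theta,\qquad N=\frac{\varepsilon z^2}\lambda,\quad\Theta=\gamma(\zeta)\Big(1+\frac{\gamma(\zeta)}\zeta\Big).\tag{9}$$
The left side of (9) is at least $\min\{1/2,N\}$, because $s\ge1-e^{-s}$. It is also at least $\log N$, because $s+Ne^{-s}\ge1+\log N$.

Suppose $\zeta\le1/(2C(1+C))$. By (6), $\Theta\le C(1+C)\zeta$. This is at most $1/2$, and it is at most $N=\zeta z/\lambda$ by the choice of $z_0$.

Suppose instead $\zeta>1/(2C(1+C))$. By (6),
$$\Theta-2\log\zeta\le C+2\log(1+1/\zeta)+\frac{(C+2\log(1+\zeta))^2}\zeta.$$
On this range the right side is bounded by a constant depending only on $C$. Meanwhile $\log N-2\log\zeta=\log(1/(\lambda\varepsilon))$. So (9) holds for all small $\varepsilon$, uniformly in $z$ and $s$. ∎

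### A.5 Proof of Part (i) of Theorem 1

The argument follows Abreu, Pearce and Stacchetti (1990), with public randomization used as in Harris, Reny and Robson (1995). It uses two standard theorems.

- A closed-graph correspondence with nonempty convex values, from a nonempty compact convex subset of a locally convex Hausdorff space to itself, has a fixed point (Glicksberg, 1952).
- A Borel subset of a product of Polish spaces whose sections are nonempty and compact has a Borel selection (Kechris, 1995, Theorem 18.18).

Let $\mathcal X$ be the set of pairs $(U,R)$ such that $|R|\le B/\varepsilon$ and $U:V\to[0,\overline v+B/\varepsilon]$ is convex with slopes in $[0,1]$. It is convex and compact in the uniform topology. Give measures the weak topology. Call a correspondence $W:\Delta(V)\rightrightarrows\mathcal X$ *regular* if it has nonempty convex values and a closed graph.

*Responses.* For $M\in\mathcal M$, let $q_i$ and $p_i$ be the trade probability and expected payment after message $i\in\{0,\dots,K\}$. A *$W$-response* to $M$ at $\mu$ consists of probabilities $a_i$, beliefs $\mu_i$, and pairs $(U_i,R_i)\in W(\mu_i)$ such that
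$$\sum_ia_i\mu_i=\mu,\qquad a_i\int(U-u_i)\,d\mu_i=0\quad\text{for all }i.$$
Here $u_i(v)=q_iv-p_i+\delta(1-q_i)U_i(v)$ and $U=\max_iu_i$. The response has *value* $(U,R)\in\mathcal X$, where $R=\sum_ia_i(p_i+\delta(1-q_i)R_i)$. For regular $W$, the triples consisting of $\mu$, $M$ and a response form a compact set, on which the value is continuous.

Responses exist. Fix $\xi>0$, and consider tuples $(\nu_i,U_i,R_i)_i$ in which the $\nu_i$ are nonnegative measures summing to $\mu$. Set $\mu_i=(\nu_i+\xi\mu)/(\nu_i(V)+\xi)$. Map each tuple to the set of tuples in which $(\nu_i')_i$ maximizes $\sum_i\int u_i\,d\nu_i'$ and $(U_i',R_i')\in W(\mu_i)$. This correspondence has a fixed point. As $\xi\downarrow0$, any limit of fixed points and their beliefs $\mu_i$ is a response, with $a_i=\nu_i(V)$.

*Self-generation.* Let $r_W(\mu)$ be the supremum over $M$ of the lowest revenue among $W$-responses to $M$ at $\mu$. It is lower semicontinuous, being a supremum of such functions.

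Let $D_W(\mu)$ be the set of pairs of a mechanism and a response with revenue at least $r_W(\mu)$. It contains a revenue-maximizing pair, and $D_W$ has a closed graph. Let $\Phi(W)(\mu)$ be the set of average values of probability measures on $D_W(\mu)$. Then $\Phi(W)$ is regular, and $\Phi$ preserves inclusion.

Set $W_0\equiv\mathcal X$ and $W_{n+1}=\Phi(W_n)$. This sequence decreases to a regular $W$. For each $\mu$ and $M$, the compact sets of $W_n$-responses decrease to the set of $W$-responses. Hence $r_{W_n}\uparrow r_W$ and $\bigcap_nD_{W_n}(\mu)\subseteq D_W(\mu)$. Taking weak limits of the representing measures gives $W\subseteq\Phi(W)$.

*Strategies.* Let the state be $(\mu,x)$ with $x\in W(\mu)$, starting from $F$ and any point of $W(F)$. The public signal selects an element of $D_W(\mu)$ so that the average value is $x$. The seller offers its mechanism, and its response is played. After any other offer, a lowest-revenue response to that offer is played.

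The buyer sends message $i$ with probability $a_i\,(d\mu_i/d\mu)(v)$. On the $\mu$-null set where this is not a distribution over maximizers of $u_i(v)$, he sends the first maximizer. After message $i$ and no trade, the next state is $(\mu_i,(U_i,R_i))$.

All selections can be made Borel by the selection theorem, and the densities have jointly Borel versions. Beliefs satisfy Bayes' rule. Payoffs are bounded and discounted, so the promised values are the actual continuation payoffs. No type of buyer has a profitable one-shot deviation, and the seller's one-shot deviations earn at most $r_W(\mu)$. The profile is a PBE. ∎
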